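# Exit-path ∞-categories classify stratified spaces up to stable homeomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** The stratified homotopy hypothesis says that the exit-path ∞-category of a stratified space determines its stratified homotopy type. We prove that it determines the homeomorphism type after multiplication by Hilbert space. For Whitney stratified sets, topological pseudomanifolds, and more generally Polish homotopically stratified spaces with ANR strata, $X\times\ell^2\cong Y\times\ell^2$ if and only if $\mathrm{Exit}(X)\simeq \mathrm{Exit}(Y)$. Every countable abstract stratified homotopy type, over a poset with the ascending chain condition, is realized by a separable conically stratified Hilbert manifold, unique up to homeomorphism. Homeomorphisms, open embeddings and maps of these manifolds correspond, as spaces, to equivalences, left fibrations and functors. We also prove the Ayala–Francis–Rozenblyum conjecture that Exit is fully faithful on $C^0$ stratified spaces.

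## 1. Introduction

### Previous results

The stratified homotopy hypothesis asks how much of a space its exit-path ∞-category remembers, and which ∞-categories occur. Write $\mathrm{Str}_P$ for the ∞-category of ∞-categories with a conservative functor to a poset $P$.

* Miller [Mil] proved that homotopy equivalences between Quinn's homotopically stratified spaces [Q] are detected on strata and homotopy links.
* Ayala, Francis and Rozenblyum [AFR] treated full faithfulness for conically smooth spaces and conjectured it for the $C^0$ stratified spaces of [AFT]. They also conjectured that every finite ∞-category whose endomorphisms are invertible comes from a conically smooth space. This second conjecture is false [V, Te].
* Haine [Ha], building on Douteau [D] and Henriques, identified $\mathrm{Str}_P$ with a localization of the category of those spaces whose exit paths form an ∞-category.
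* Waas [W] proved the strongest version so far, a Quillen equivalence of semi-model categories. It computes the actual mapping spaces between bifibrant objects. These include Whitney stratified spaces and manifold stratified spaces with suitable mapping cylinder neighbourhoods.

A general $C^0$ stratified space need not have such neighbourhoods. The spaces that realize a given ∞-category in [Ha, W] are not shown to be conically stratified. Finally, all these results are statements up to homotopy.

### Definitions

All posets satisfy the **ascending chain condition**, as in Lurie's exodromy theorem [HA, A.9.3]. Thus, to prove a statement for $p\in P$, we may assume it for all $q>p$.

A stratified space is a continuous map $X\to P$, where the open subsets of $P$ are the upward closed ones. We write $X_p$, $X_{>p}$, $X_{\ge p}$ for the evident preimages. Maps, homotopies and homeomorphisms of stratified spaces are over $P$ unless stated otherwise. A product with an unstratified space is stratified by projection. *Complete* means completely metrizable, and $I=[0,1]$.

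For $L$ stratified over $P_{>p}$, the cone $CL=\{*\}\sqcup\big((0,\infty)\times L\big)$ has its vertex in stratum $p$. The sets of points of height $<\varepsilon$ form a neighbourhood basis of the vertex. A *chart of type $p$* is an open subset homeomorphic to $Z\times CL$, with $Z$ nonempty and unstratified. A space $X$ is *conically stratified* if each point of each $X_p$ lies in a chart of type $p$ [HA, A.5.5].

Fix an infinite cardinal $\kappa$ and put $H=\ell^2(\kappa)$. The main case is $H=\ell^2$.

**Definition.** A *conical ANR* is a metrizable conically stratified space whose strata are absolute neighbourhood retracts. A *stratified $H$-manifold* is a complete conical ANR of weight $\le\kappa$ whose strata are locally homeomorphic to $H$.

Let $\mathrm{Map}(X,Y)$ be the Kan complex whose $n$-simplices are the maps $X\times\Delta^n\to Y\times\Delta^n$ over $\Delta^n$. The open embeddings and the homeomorphisms form Kan subcomplexes $\mathrm{Emb}(X,Y)$ and $\mathrm{Homeo}(X,Y)$. We write $\mathrm{Exit}(X)$ for Lurie's exit-path simplicial set.

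We call a functor $F:\mathcal C\to\mathcal D$ a *left fibration* if all the functors $\mathcal C_{x/}\to\mathcal D_{Fx/}$ are equivalences. Equivalently, $F$ is right orthogonal to $\{0\}\subset\Delta^1$. It is then right orthogonal to the inclusion of an initial object into any ∞-category.

An ∞-category has *size $\le\kappa$* if it is equivalent to a simplicial set with at most $\kappa$ simplices.

### New results

**Theorem A (classification).** For stratified $H$-manifolds $M,N$ over $P$, the functor Exit induces homotopy equivalences
$$\begin{aligned}\mathrm{Homeo}(M,N)&\simeq\{\text{equivalences }\mathrm{Exit}\,M\to\mathrm{Exit}\,N\},\\ \mathrm{Emb}(M,N)&\simeq\{\text{left fibrations }\mathrm{Exit}\,M\to\mathrm{Exit}\,N\},\\ \mathrm{Map}(M,N)&\simeq\mathrm{Map}_{\mathrm{Str}_P}(\mathrm{Exit}\,M,\mathrm{Exit}\,N).\end{aligned}$$
The first two spaces on the right are unions of components of the third.

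**Theorem B (realization).** An object of $\mathrm{Str}_P$ is the exit-path ∞-category of a stratified $H$-manifold if and only if it has size $\le\kappa$. By Theorem A, this manifold is unique up to homeomorphism.

**Theorem C (recognition).** Let $X$ be a complete stratified space of weight $\le\kappa$. Then $X\times H$ is a stratified $H$-manifold if and only if $X$ is homotopically stratified (see §8) and has ANR strata.

Thus Quinn's homotopical condition and Lurie's geometric one agree after stabilization. Theorems A and C give the result of the title.

**Corollary.** Let $X,Y$ be separable complete homotopically stratified spaces over $P$ with ANR strata. Then
$$X\times\ell^2\cong Y\times\ell^2\iff \mathrm{Exit}(X)\simeq\mathrm{Exit}(Y)\ \text{ in }\mathrm{Str}_P .$$

Call a conical ANR $X\to P$ *reduced* if its strata are nonempty and connected and $p\le q$ means $X_p\subset\overline{X_q}$. Then $P$ is the poset of isomorphism classes of $\mathrm{Exit}(X)$.

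**Theorem D (conical homotopy hypothesis).** Consider the ∞-category of reduced conical ANRs and stratified maps covering arbitrary maps of posets. Exit embeds it fully faithfully in $\mathrm{Cat}_\infty$. The essential image consists of the ∞-categories with no infinite sequence $x_0\to x_1\to\cdots$ of non-invertible morphisms.

A $C^0$ stratified space, indexed as usual by its connected strata, is a reduced conical ANR. The chain condition holds because each point has a neighbourhood meeting only finitely many strata. So Theorem D contains the $C^0$ conjecture of [AFR]. Theorem B shows that the realization statement conjectured there becomes true with Hilbert manifolds as strata.

Unlike [Ha], we assume the chain condition, and Theorem B requires it. Indeed, suppose $\mathrm{Exit}(X)$ is an infinite chain $p_0<p_1<\cdots$. Then $X$ is the union of the closed nowhere dense sets $X_{\le p_n}$, so it is not complete.

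### Method and credits

For a single stratum, Theorems A–C belong to the classical theory of Hilbert manifolds [He, HS, T1]. To my knowledge, Theorems A–D are new in the generality stated.

The main idea is to treat all strata at once. For a homotopy equivalence $X\to Y$, we show that both projections of the stratified mapping path space are *soft*. A soft map becomes a trivial bundle after multiplication by $H$. A trivialization is a map over the base, so it automatically preserves strata.

Section 3 is a fibrewise form of Toruńczyk's factor theorem and uses his idea of regular retractions [T1]. Fibrewise results of this kind go back to Toruńczyk and West [TW]. Section 4 adapts constructions of Wong [Wo], Renz [R], and Anderson and Schori [AS]. We prove the forms we need.

We use standard facts about metric spaces and ANRs [Sa], standard ∞-category theory [HTT], and the following results.

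* **(L)** If $X$ is conically stratified, then $\mathrm{Exit}(X)$ is an ∞-category. For every open cover of $X$, it is the colimit of the ∞-categories $\mathrm{Exit}(U_\sigma)$ of the finite intersections $U_\sigma$ [HA, A.6.4, A.7.1].
* **(T)** Every infinite-dimensional Fréchet space of density $\kappa$ is homeomorphic to $H$ (Anderson, Kadec, Toruńczyk [T2]).
* **(M)** Suppose an open cover of a paracompact space $X$ is closed under open subsets, unions of two members, and disjoint unions. Then it contains $X$ [Mic].

## 2. Soft maps and homotopy extension

In §§2–4 all spaces are metrizable. A *pair* $(Z,A)$ is a metrizable space with a closed subset.

Let $V\subset Y$ be open and let $\pi:W\to V$ be continuous. The *teardrop* of $\pi$ is $(Y\setminus V)\sqcup W$, with the coarsest topology in which open subsets of $W$ are open and the projection to $Y$ is continuous. Cones are teardrops.

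A teardrop is metrizable. To see this, embed $W$ in the unit sphere of a Banach space $E$. Then embed the teardrop in $Y\times E$ by $y\mapsto(y,0)$ and $w\mapsto(\pi w,\ \mathrm{dist}(\pi w,Y\setminus V)\,w)$. If $Y$ and $W$ are complete, so is the teardrop, since it is a union of two complete subspaces.

A map $\pi:W\to Y$ is *soft* if, for every pair $(Z,A)$ and continuous $b:Z\to Y$, each lift $a:A\to W$ of $b|_A$ extends to a lift of $b$. It is *locally soft* if $a$ always extends to a lift on a neighbourhood of $A$. Both classes are closed under composition, pullback and retracts over $Y$. Open embeddings are locally soft.

**Lemma 2.1.**
(a) If $W$ is covered by open sets on which $\pi$ is locally soft, then $\pi$ is locally soft.

(b) Let $C_YW$ be the teardrop of $W\times(0,\infty)\to Y\times(0,\infty)\subset Y\times[0,\infty)$. If $\pi$ is locally soft, then $C_YW\to Y$ is soft.

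*Proof.* (a) This is Hanner's argument for ANRs. By (M) there are two cases to consider.

If $W$ is a disjoint union of open sets $W_i$, the closed sets $a^{-1}W_i$ form a discrete family. They have disjoint neighbourhoods, and we extend on each separately.

If $W=W_1\cup W_2$, choose $u:Z\to I$ equal to $0$ on $A\setminus a^{-1}W_2$ and to $1$ on $A\setminus a^{-1}W_1$. Put $Z_1=\{u\le\frac12\}$, $Z_2=\{u\ge\frac12\}$ and $Z_0=Z_1\cap Z_2$. After shrinking $Z$ around $A$, we can extend $a|_{A\cap Z_0}$ to a lift $Z_0\to W_1\cap W_2$. Now extend from $(A\cup Z_0)\cap Z_i$ to a neighbourhood in $Z_i$, with values in $W_i$, and glue.

(b) Let $a:A\to C_YW$ have height function $t$, and put $A_0=t^{-1}(0)$. The $W$-component of $a$ extends from $A\setminus A_0$ to a lift on an open set $O\subset Z\setminus A_0$. By Tietze's theorem, $t$ extends to a function $Z\to[0,\infty)$ vanishing off $O$. Together these define the lift. ∎

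For a stratified space $X$, let $X^I$ be the space of paths that stay in one stratum. Call $X$ *Borsuk* if $\mathrm{ev}_0:X^I\to X$ is soft. Equivalently, for every stratified pair $(Z,A)$, every map $Z\times0\cup A\times I\to X$ extends to $Z\times I$. In that case $\mathrm{Map}(Z,X)\to\mathrm{Map}(A,X)$ is a Kan fibration.

It suffices that $\mathrm{ev}_0$ be locally soft. Indeed, if paths $\gamma_z$ are defined for $z$ in a neighbourhood of $A$, replace them by $t\mapsto\gamma_z(u(z)t)$, where $u:Z\to I$ is $1$ on $A$ and is supported in that neighbourhood.

We shall often use the following description of maps into a cone.

> **(C)** Let $T$ be stratified over $P_{\ge p}$. A map $T\to CL$ is the same as a map $T_{>p}\to L$ together with a continuous height function $T\to[0,\infty)$ whose zero set is $T_p$.

Height functions extend from any closed subset $K\subset T$. Extend by zero over $T_p$, apply Tietze's theorem, and add the distance to $K\cup T_p$.

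**Lemma 2.2.**
(a) The Borsuk property is local. It passes to open subsets, retracts, cones, and products with ANRs.

(b) Conical ANRs are Borsuk.

(c) If $X$ is complete, so is $X^I$.

*Proof.* (a) For open subsets, use that local softness suffices. Retracts are clear, cones follow from (C), and products follow from Borsuk's homotopy extension theorem.

Suppose $X$ is covered by Borsuk open sets. Then $X^I$ is covered by the open sets
$$\{\gamma:\ \gamma[\tfrac{k-1}n,\tfrac kn]\subset U_k\text{ for all }k\}\cong U_1^I\times_X\cdots\times_XU_n^I$$
with each $U_k$ Borsuk. On such a set, $\mathrm{ev}_0$ is a composite of pullbacks of the locally soft maps $U_k^I\to X$. Apply Lemma 2.1(a).

(b) Let $Z\times CL$ be a chart of type $p$. By induction and locality, $X_{>p}$ is Borsuk. So is $L$, which is a retract of the open subset $Z\times(0,\infty)\times L$. Since $Z$ is an ANR, the chart is Borsuk.

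(c) By induction $(X_{>p})^I$ is locally complete, hence complete. So $(X_{\ge p})^I=(X_p)^I\cup(X_{>p})^I$ is complete. These open sets cover $X^I$. ∎

Let $X,Y$ be Borsuk, let $D$ be unstratified, and let $f:X\times D\to Y\times D$ be a map over $D$. Define
$$W_f=\{(x,d,\gamma)\in X\times D\times Y^I:\gamma(0)=f_d(x)\},$$
with projections $s(x,d,\gamma)=(x,d)$ and $e(x,d,\gamma)=(\gamma(1),d)$.

**Proposition 2.3.**
(a) The map $s$ is soft.

(b) If $f$ is a homotopy equivalence, then $e$ is soft.

(c) Suppose each point of $X\times D$ has an open neighbourhood $U\times D'$ on which $f$ restricts to a homotopy equivalence $f':U\times D'\to V\times D'$, with $V\subset Y$ open. Then $e$ is locally soft.

*Proof.* (a) The map $s$ is a pullback of $\mathrm{ev}_0$.

(b) First, $e$ has the right lifting property against the stratified inclusions $Z\times0\cup A\times I\subset Z\times I$. The $D$-component of a lift is given, and the $X$-component extends because $X$ is Borsuk. The path component is then a map $Z\times I^2\to Y$, prescribed over $A$ and on three sides of the square. A square with three marked sides is homeomorphic to a square with one marked side. So this map extends because $Y$ is Borsuk.

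It follows that
$$\mathrm{Map}(Z,W_f)\to\mathrm{Map}(A,W_f)\times_{\mathrm{Map}(A,Y\times D)}\mathrm{Map}(Z,Y\times D)$$
is a Kan fibration for every stratified pair. The space $W_f$ deformation retracts onto $X\times D$, where $e$ restricts to $f$. So $e$ is a homotopy equivalence, and the displayed fibration is trivial. Its surjectivity on vertices says that $e$ is soft.

(c) The conditions $(x,d)\in U\times D'$ and $\gamma[0,\varepsilon]\subset V$, for $0<\varepsilon<1$, define an open subset of $W_f$ homeomorphic to $W_{f'}\times_YY^I$. Such subsets cover $W_f$. On each of them, $e$ is a pullback of the locally soft map $W_{f'}\to V\times D'\subset Y\times D$, followed by the soft map $\mathrm{ev}_1\times\mathrm{id}_D$. Apply Lemma 2.1(a). ∎

## 3. Soft maps are stably trivial

**Theorem 3.1.** Let $\pi:W\to X$ be soft, with $W$ complete of weight $\le\kappa$. Then $W\times H\cong X\times H$ over $X$.

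*Proof.* **Step 1.** We embed $W$ as a closed subset of a Banach space $E$ of density $\le\kappa$, and construct a map $R:X\times E\to W$ over $X$ such that
$$\|R(\pi w,y)-w\|\le48\,\|y-w\|\qquad(w\in W,\ y\in E).\tag{1}$$

Choose a closed embedding $j$ of $W$ in a Banach space $E_0$. Softness gives a map $r:X\times E_0\to W$ over $X$ with $r(\pi w,jw)=w$. For $S\subset W$ put
$$\widehat S=r(\pi S\times\mathrm{conv}\,jS)\supset S.$$
By continuity of $r$, every neighbourhood of a point $w$ contains $\widehat S$ for some neighbourhood $S$ of $w$.

Using star refinements, choose open covers $\mathcal U_0=\{W\},\mathcal U_1,\mathcal U_2,\dots$ with the following property. For $n\ge1$ and $U\in\mathcal U_n$, the star $S$ of $U$ in $\mathcal U_n$ has $\mathrm{diam}\,jS<2^{-n}$, and $\widehat S$ lies in a member of $\mathcal U_{n-1}$.

The relations $N_n=\bigcup_{U\in\mathcal U_n}U\times U$ satisfy $N_n\circ N_n\circ N_n\subset N_{n-1}$. The metrization lemma [K, Ch. 6, Lemma 12] therefore gives a pseudometric $\rho\le1$ with
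$$N_n\subset\{\rho<2^{-n}\}\subset N_{n-1}\qquad(n\ge1).$$
These inclusions show that $\rho$ is a complete metric inducing the topology of $W$. Moreover,
$$\mathrm{diam}_\rho\widehat S\le8\,\mathrm{diam}_\rho S\qquad(S\subset W).\tag{2}$$
This is trivial if the diameter of $S$ is $0$ or at least $1/8$. Otherwise it lies in $[2^{-n-1},2^{-n})$ for some $n\ge3$. Then $S$ lies in the star of a point in $\mathcal U_{n-1}$. So $\widehat S$ lies in a member of $\mathcal U_{n-2}$ and has diameter at most $2^{2-n}$.

Embed $(W,\rho)$ isometrically in a Banach space $E$ of density $\le\kappa$. The image is closed. Dugundji's formula extends $j$ to a continuous map $g:E\to E_0$ with
$$g(y)\in\mathrm{conv}\,j\{w\in W:\|y-w\|\le3\,\mathrm{dist}(y,W)\}.$$
Explicitly, take a locally finite partition of unity $\chi_i$ on $E\setminus W$ subordinate to balls $B(y_i,d_i/4)$, where $d_i=\mathrm{dist}(y_i,W)$. Choose $w_i\in W$ within $2d_i$ of $y_i$, and put $g=\sum\chi_i\,j(w_i)$ off $W$.

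Set $R(x,y)=r(x,g(y))$. Given $w$ and $y$, let $S$ be the set of points of $W$ within $3\|y-w\|$ of $y$. Both $w$ and $R(\pi w,y)$ lie in $\widehat S$, so (2) gives (1).

**Step 2.** Let $F$ be the space of sequences $a=(a_n)_{n\ge1}$ in $E$ with $2^n\|a_n\|\to0$. Put $|a|_n=\sup_{k\ge n}2^k\|a_k\|$. Then $F$ is a Banach space with norm $|\cdot|_1$. We show that $X\times F\cong W\times F$ over $X$.

Given $(x,a)\in X\times F$, put $w_0=0\in E$ and define recursively
$$y_n=w_{n-1}+a_n,\qquad w_n=R(x,y_n).$$
By (1), $\|w_n-w_{n-1}\|\le48\|a_n\|$ for $n\ge2$. So $w_n$ converges, locally uniformly in $(x,a)$, to a point $w\in W$ over $x$. Put $b_n=y_n-w$. For $n\ge2$ we have $\|b_n\|\le\|a_n\|+48\sum_{k\ge n}\|a_k\|$, and hence $|b|_n\le97|a|_n$. Thus $b\in F$.

Conversely, given $(w,b)\in W\times F$, put
$$x=\pi w,\qquad y_n=w+b_n,\qquad w_0=0,\qquad w_n=R(x,y_n),\qquad a_n=y_n-w_{n-1}.$$
By (1), $\|w_n-w\|\le48\|b_n\|$. So $w_n\to w$, and $|a|_n\le97|b|_{n-1}$ for $n\ge2$.

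The two constructions are mutually inverse, and each is continuous in every coordinate. A sequence in $F$ converges exactly when it converges coordinatewise and its tails $|\cdot|_n$ tend to zero uniformly. The tail estimates therefore show that both constructions are continuous.

Finally, $F\times H\cong H$ by (T). ∎

**Corollary 3.2.** Let $W,X,Y$ be complete of weight $\le\kappa$.

(a) If $X$ and $Y$ are homotopy equivalent Borsuk spaces, then $X\times H\cong Y\times H$.

(b) If $W\to Y$ is locally soft, there is an open embedding $W\times H\to Y\times H$ over $Y$.

*Proof.* (a) Apply Theorem 3.1 to both projections of $W_f$, which is complete by Lemma 2.2(c).

(b) By Lemma 2.1(b), $W\times H\cong W\times(0,\infty)\times H\subset C_YW\times H\cong Y\times H$. ∎

## 4. Absorbing a Hilbert factor

Let $H^\infty$ be the countable product of copies of $H$. By (T), $H^\infty\cong H$.

Choose a path of linear isometries of $H\times H$ from the identity to the swap. For example, give $H$ a complex structure and use a path in $U(2)$. For integers $n\ge1$, define $\varphi_n:H^\infty\times H\to H^\infty$ by
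$$\varphi_n(x,v)=(x_1,\dots,x_n,v,x_{n+1},\dots).$$
Interpolate between $\varphi_n$ and $\varphi_{n+1}$ by applying the chosen path in slots $n+1$ and $n+2$. This gives an isotopy of homeomorphisms $\varphi_t$, for $1\le t<\infty$.

Let $\eta_t$ be the $H^\infty$-component of $\varphi_t^{-1}$. Both $\varphi_t$ and $\eta_t$ preserve the first $\lfloor t\rfloor$ coordinates. Hence both extend continuously to $t=\infty$, by $\varphi_\infty(x,v)=x$ and $\eta_\infty=\mathrm{id}$. We use the same notation after taking the product with any space.

**Lemma 4.1.** Let $f:B\times H^\infty\to B'\times H^\infty$ be a map, and let $G:B\times H^\infty\times H\to B'\times H^\infty\times H$ be a map covering $f$. Then
$$F_t=\varphi_tG\varphi_t^{-1},\qquad F_\infty=f$$
is a homotopy parametrized by $[1,\infty]$.

Suppose also that $f$ is an open embedding and that $G$ is a homeomorphism onto $\mathrm{im}(f)\times H$. Then $(m,t)\mapsto(F_tm,t)$ is an open embedding. It is a homeomorphism if $f$ is.

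*Proof.* The points $F_t(m)$ and $f(\eta_tm)$ have the same $B'$-coordinate and the same first $\lfloor t\rfloor$ coordinates in $H^\infty$. This gives continuity at $t=\infty$.

Under the extra hypotheses, the image is the open set $\{(m',t):\eta_tm'\in\mathrm{im}f\}$. The inverse is given by the same formula applied to $f^{-1}$ and $G^{-1}$, so it is continuous for the same reason. ∎

**Lemma 4.2.** A bundle with fibre $H$ over $V=V_1\cup V_2$ that is trivial over the open sets $V_1$ and $V_2$ is trivial.

*Proof.* Regard the transition map $g$ as a homeomorphism of $(V_1\cap V_2)\times H^\infty$. All isotopies in this proof are over $V_1\cap V_2$.

By Lemma 4.1, $g$ is isotopic to $\varphi_1(g\times\mathrm{id})\varphi_1^{-1}$. Identify $H^\infty\times H$ with $H\times H$ and conjugate by the path to the swap. This isotopes $g\times\mathrm{id}$ to a homeomorphism covering the identity of $(V_1\cap V_2)\times H^\infty$. Applying Lemma 4.1 again, we get an isotopy $g_u$ with $g_0=\mathrm{id}$ and $g_1=g$.

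Let the trivializations be $\alpha_1$ and $\alpha_2=g\alpha_1$. Choose $u:V\to I$ equal to $0$ near $V\setminus V_2$ and to $1$ near $V\setminus V_1$. Then $g_u\alpha_1$ extends to a global trivialization. ∎

**Theorem 4.3.** Every stratified $H$-manifold $M$ is homeomorphic to $M\times H$.

*Proof.* Call a map a *near-homeomorphism* if, for each open cover $\mathcal U$ of its target, it is $\mathcal U$-close to a stratum-preserving homeomorphism. By star refinement, near-homeomorphisms are closed under composition. Call $V$ *stable* if the projection $V\times H\to V$ is a near-homeomorphism.

We apply (M) to the open sets of $M$ all of whose open subsets are stable. Disjoint unions are clear, so two steps remain.

*Step 1: every open subset $V$ of a product $B\times H^\infty$ is stable.* This applies to the charts $H\times CL$, which cover $M$.

Fix an open cover $\mathcal U$ of $V$. Say that a set or function *has level $n$* if it depends only on the $B$-coordinate and the first $n$ coordinates of $H^\infty$. Let $O_n$ be the union of the open sets of level $n$ that lie in a member of $\mathcal U$. These sets increase and exhaust $V$. Choose continuous functions $0\le g_1\le g_2\le\cdots$, with $g_n$ of level $n$ and positive exactly on $O_n$.

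Define a continuous function $\tau:V\to(1,\infty)$ by
$$\int_1^{\tau(m)}g_{\lfloor t\rfloor}(m)\,dt=1 .$$
Put $n=\lfloor\tau(m)\rfloor$, so that $m\in O_n$. If $m'$ agrees with $m$ up to level $n$, then $m$ and $m'$ lie in a common member of $\mathcal U$, and $\tau(m')=\tau(m)$. Therefore $(m,v)\mapsto\varphi_{\tau(m)}(m,v)$ is a homeomorphism $V\times H\to V$, with inverse $m'\mapsto\varphi_{\tau(m')}^{-1}(m')$. It is $\mathcal U$-close to the projection.

*Step 2: if $V_1$, $V_2$ and $V_1\cap V_2$ are stable open sets, then $V=V_1\cup V_2$ is stable.*

For $O$ open in a space $Y$, let $Y[O]$ be the teardrop of $O\times H\to O$. If $O$ is stable, then $Y[O]\to Y$ is a near-homeomorphism. Indeed, choose a homeomorphism $h:O\times H\to O$ as close to the projection as desired, with
$$\mathrm{dist}(h(m,v),m)<\tfrac12\mathrm{dist}(m,Y\setminus O).$$
It extends by the identity to a homeomorphism $Y[O]\to Y$.

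The preimage of $V_2$ in $V[V_1]$ is $O=V_2[V_1\cap V_2]$. It is homeomorphic to $V_2$, hence stable. So the composite
$$T:=V[V_1]\times_VV[V_2]=V[V_1][O]\to V[V_1]\to V$$
is a near-homeomorphism.

Over $V_1$ we have $T\cong V_1[V_1\cap V_2]\times H^\infty$. Choose a continuous $t:V_1\to[1,\infty]$ that is finite exactly on $V_1\cap V_2$. Then $(m,v,x)\mapsto(m,\varphi_{t(m)}(x,v))$ is a homeomorphism from this space to $V_1\times H^\infty$. So $T$ is a trivial bundle over $V_1$, and likewise over $V_2$. By Lemma 4.2, $T\cong V\times H$ over $V$. Hence $V$ is stable. ∎

## 5. Full faithfulness

**Lemma 5.1.** Let $L$ be metrizable, and let $CL$ have its vertex in stratum $p$.

(a) For metrizable $T$ over $P_{\ge p}$, the restriction $\mathrm{Map}(T,CL)\to\mathrm{Map}(T_{>p},CL)$ is an equivalence.

(b) If $\mathrm{Exit}(CL)$ is an ∞-category, then its vertex is initial, and $\mathrm{Exit}(CL)\simeq\mathrm{Exit}(L)^{\triangleleft}$.

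(c) Let $V$ be an open subset of a conical ANR $Y$, and allow $L$ to be stratified over $P_{\ge p}$. For $y\in V_p$, the evaluations at the vertex
$$\mathrm{Map}(CL,V)\to\mathrm{Sing}\,V_p,\qquad \mathrm{Map}(CL,Y)\to\mathrm{Sing}\,Y_p$$
have the same homotopy fibre over $y$. In particular, $\mathrm{Exit}\,V\to\mathrm{Exit}\,Y$ is a left fibration.

*Proof.* (a) Use (C). Height functions form a nonempty convex set, so both sides are equivalent to $\mathrm{Map}(T_{>p},L)$.

(b) Apply (a) to $T=[0,1]$, with $0$ in stratum $p$ and the rest in stratum $q>p$. It shows that the endpoint map, from exit paths starting at the vertex to $(CL)_q$, is an equivalence. Its homotopy fibres are the mapping spaces out of the vertex. There are no morphisms from other objects to the vertex.

(c) Both evaluations are Kan fibrations by Lemma 2.2, so we may compare strict fibres. A compact family of maps sending the vertex to $y$ sends all points of height $\le\varepsilon$ into $V$, for some $\varepsilon>0$. Precompose with the linear deformation of the height $t$ to $\min(t,\varepsilon)$. This moves the family into $V$, and maps already in $V$ stay there. So the inclusion of fibres is a weak equivalence.

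Taking $L$ to be a point gives orthogonality to $\{0\}\subset\Delta^1$. ∎

For a map of posets $\psi:P\to Q$, write $\mathrm{Map}_\psi$ and $\mathrm{Fun}_\psi$ for the Kan complexes of maps and of functors covering $\psi$.

**Theorem 5.2.** For conical ANRs $X\to P$ and $Y\to Q$, the natural map
$$\Theta:\mathrm{Map}_\psi(X,Y)\to\mathrm{Fun}_\psi(\mathrm{Exit}\,X,\mathrm{Exit}\,Y)$$
is an equivalence. In particular, a map over $P$ between conical ANRs that induces an equivalence on Exit is a homotopy equivalence.

*Proof.* Call a metrizable $P$-stratified space $T$ *good* if $\mathrm{Exit}(T)$ is an ∞-category and $\Theta$ is an equivalence for the source $T$ and all $Y$ and $\psi$. Goodness is homotopy invariant and passes to retracts.

*Descent.* Let $\{U_i\}$ be an open cover of $T$ whose finite intersections $U_\sigma$ are good. Suppose $\mathrm{Exit}\,T$ is an ∞-category and is the colimit of the $\mathrm{Exit}\,U_\sigma$. We claim that $T$ is good.

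Following Segal [Se], form $B=\big(\coprod_\sigma U_\sigma\times\Delta^\sigma\big)/\!\sim$, where $\sigma$ runs over nonempty finite sets of indices. A locally finite partition of unity with supports in the $U_i$ gives a section of $B\to T$. Linear interpolation deforms $B$ onto this section over $T$. Hence
$$\mathrm{Map}_\psi(T,Y)\simeq\mathrm{Map}_\psi(B,Y)=\operatorname{holim}_\sigma\mathrm{Map}_\psi(U_\sigma,Y).$$
The target of $\Theta$ is the corresponding limit, which proves the claim.

By descent and (L), it suffices to show that every open subset of a chart $Z\times CL\subset X$ is good. Let the chart have type $p$. By induction and descent, every open subset of $X_{>p}$ is good.

*The cone $T=CL$ is good.* Its Exit is a retract of that of the chart, so it is an ∞-category. Put $q=\psi(p)$. Both sides of $\Theta$ map to $\mathrm{Sing}\,Y_q$ by evaluation at the vertex, and we compare the homotopy fibres over a point $y$.

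Neither fibre changes when $Y$ is replaced by an open neighbourhood $V$ of $y$. For the source of $\Theta$, this is Lemma 5.1(c). For the target, it holds because the vertex is initial and $\mathrm{Exit}\,V\to\mathrm{Exit}\,Y$ is a left fibration. So we may assume that $Y=Z'\times CL'$ is a chart of type $q$, and treat its two factors separately.

For the factor $Z'$, both sides are equivalent to $\mathrm{Sing}\,Z'$ by evaluation at the vertex.

For the factor $CL'$, let $T^+\subset T$ be the open part lying over $Q_{>q}$. It is a retract of the open set $Z\times T^+\subset X_{>p}$, so it is good. Since $CL'$ is a retract of $Y$, the map $\Theta$ is an equivalence for the source $T^+$ and the target $CL'$. It remains to see that restriction from $T$ to $T^+$ is an equivalence on both sides.

For maps, this is Lemma 5.1(a). For functors, note that a functor covering $\psi$ sends all objects outside $T^+$ to the initial vertex, and that these objects receive no morphisms from $T^+$. Such functors are therefore exactly the left Kan extensions of their restrictions, and [HTT, 4.3.2.15] applies.

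*For every ANR $S$, the product $S\times CL$ is good.* Up to homotopy equivalence, $S$ is a simplicial complex with the metric topology. Cover it by the open stars of vertices, whose finite intersections are empty or contractible. We have $\mathrm{Exit}(S\times CL)=\mathrm{Sing}\,S\times\mathrm{Exit}(CL)$, and products preserve colimits in $\mathrm{Cat}_\infty$. So descent applies.

*Every open $U\subset Z\times CL$ is good.* A partition of unity gives a continuous $\varepsilon:U_p\to(0,\infty)$ such that
$$N=\{(z,c):z\in U_p,\ \mathrm{height}(c)<\varepsilon(z)\}\subset U.$$
Rescaling heights gives $N\cong U_p\times CL$, so $N$ is good. Apply descent to $U=N\cup U_{>p}$. ∎

## 6. Proof of Theorem A

The statement about Map is Theorem 5.2. By Lemma 5.1(c), open embeddings induce left fibrations.

Let $D$ be a disc of dimension $n\ge0$, and let $f:M\times D\to N\times D$ be a map over $D$. We treat two cases together:

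* **(h)** each $\mathrm{Exit}(f_d)$ is an equivalence, and $f$ is a homeomorphism over $\partial D$;
* **(e)** each $\mathrm{Exit}(f_d)$ is a left fibration, and $f$ is an open embedding over $\partial D$.

It suffices to deform $f$ over $D$ to a homeomorphism, respectively an open embedding, by a homotopy that is a family of such maps over $\partial D$.

After a radial reparametrization, the boundary condition holds over an open collar $O$ of $\partial D$. By Theorem 4.3 we may write $M=B\times H^\infty$ and $N=B'\times H^\infty$.

**Step 1: the path space.** In case (h), $f$ is a homotopy equivalence by Theorem 5.2. So $e:W_f\to N\times D$ is soft.

In case (e), fix $(x,d)$ with $x\in M_p$. Choose a chart $V\cong H\times CL'$ of type $p$ around $f_d(x)$. Then choose a chart $U\cong H\times CL$ of type $p$ around $x$, and a convex open neighbourhood $D'$ of $d$, with $f(U\times D')\subset V\times D'$. By Lemma 5.1,
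$$\mathrm{Exit}\,U\simeq(\mathrm{Exit}\,M)_{x/}\simeq(\mathrm{Exit}\,N)_{f_d(x)/}\simeq\mathrm{Exit}\,V.$$
So $f_d:U\to V$ is a homotopy equivalence, and hence so is $f:U\times D'\to V\times D'$. By Proposition 2.3(c), $e$ is locally soft.

**Step 2: constant paths over the boundary.** Choose $\lambda:D\to I$ vanishing exactly on $\partial D$. Let $W\subset W_f$ be the closed subset where $\gamma$ is constant on $[\lambda(d),1]$. Truncation of paths retracts $W_f$ onto $W$ over $M\times D$. Hence $s:W\to M\times D$ is soft.

Over the interior of $D$, rescaling paths identifies $W$ with $W_f$, compatibly with $e$. Over $O$, the space $W$ is an open subset of
$$\Pi=\{(d,\gamma)\in O\times N^I:\gamma\text{ is constant on }[\lambda(d),1]\},$$
and in case (h) it is all of $\Pi$. The initial point map $\Pi\to N\times O$ is soft, again by truncation. Reversing paths on $[0,\lambda(d)]$ shows that the endpoint map is soft too.

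Thus $e:W\to N\times D$ is locally soft in case (e), by Lemma 2.1(a). In case (h) it is soft over each member of a two-element open cover of $N\times D$. It is then soft: cover a test space by two closed sets subordinate to this cover, and extend over them in turn.

**Step 3: stabilization.** In case (h), put $W'=W$. In case (e), put
$$W'=\{(w,t)\in W\times[0,\infty):t>0\text{ or }w\text{ lies over }O\}.$$
In the latter case $W'\to W$ is soft: extend $t$ by Tietze's theorem and add the distance to $A$. Since $e$ is an open embedding over $O$, the space $W'$ is naturally an open subset of $C_{N\times D}W$. Over $\partial D$ it is the entire preimage of $f(M\times\partial D)$.

Theorem 3.1 and Lemma 2.1(b) now give maps
$$\alpha:W'\times H\xrightarrow{\ \cong\ }M\times D\times H,\qquad\beta:W'\times H\to N\times D\times H,$$
over $M\times D$ and $N\times D$ respectively. The map $\beta$ is a homeomorphism in case (h) and an open embedding in case (e). The same holds for $G=\beta\alpha^{-1}$. Over $\partial D$, the map $G$ covers $f$ and has image $f(M\times\partial D)\times H$.

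The paths $\gamma$ give a homotopy over $D$ from $G$ to the map $G'=(f\circ\mathrm{pr},\ \mathrm{pr}_H\circ G)$, which covers $f$ everywhere. This homotopy is stationary over $\partial D$.

**Step 4: destabilization.** Parametrize this homotopy as $G_t$, with $G_1=G$ and $G_t=G'$ for $t\ge2$. Put $F_t=\varphi_tG_t\varphi_t^{-1}$ and $F_\infty=f$. By Lemma 4.1, this is a homotopy of maps $M\times D\to N\times D$. Over $\partial D\times[1,\infty]\cup D\times\{1\}$ it is a family of homeomorphisms in case (h), and of open embeddings in case (e). This is the required deformation. ∎

## 7. Proofs of Theorems B and D

**Necessity in Theorem B.** Let $M$ be a stratified $H$-manifold, and fix a basis of cardinality $\le\kappa$. For each nonempty $M_p$, some basic open set meets $M_p$ and lies in $M_{\ge p}$. That set determines $p$. So there are at most $\kappa$ nonempty strata, and each has at most $\kappa$ components.

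Let $x\in M_p$ lie in a chart $U\cong H\times CL$ of type $p$. By Lemma 5.1, the mapping spaces out of $x$ are homotopy fibres of the maps $U_q\to M_q$. These are maps between ANRs of weight $\le\kappa$, whose homotopy sets have cardinality $\le\kappa$. Hence $\mathrm{Exit}\,M$ has size $\le\kappa$ [HTT, 5.4.1.2].

**Sufficiency.** Call an object of $\mathrm{Str}_P$ *realizable* if it is equivalent to Exit of a stratified $H$-manifold.

*Claim. If $\mathcal C$ has size $\le\kappa$ and every $\mathcal C_{x/}$ is realizable, then $\mathcal C$ is realizable.*

Left fibrations over $\mathcal C$ form the ∞-category $\mathrm{Fun}(\mathcal C,\mathrm{Spaces})$. Passing to the total category preserves colimits, since the total category is a weighted colimit of the classifying functor [GHN, §7]. Let $\mathcal R$ be the full subcategory of left fibrations with realizable total category. It is closed under coproducts of at most $\kappa$ objects. We show that it is closed under pushouts.

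Every morphism between left fibrations over $\mathcal C$ is itself a left fibration. By Theorem A, a span in $\mathcal R$ is therefore realized by open embeddings $M_1\supset M_0\subset M_2$. Consider the open subsets
$$N_1=M_1\times(0,1)\cup M_0\times(0,2),\qquad N_2=M_0\times(1,3)\cup M_2\times(2,3)$$
of $M_1\times\mathbb R$ and $M_2\times\mathbb R$. Glue them along $M_0\times(1,2)$ to obtain a space $M\to(0,3)$.

The preimages of $(0,\frac32]$ and $[\frac32,3)$ are closed complete subspaces covering $M$. So $M$ is metrizable and complete, and it is a stratified $H$-manifold. The projections $N_i\to M_i$ are homotopy equivalences. By (L), $\mathrm{Exit}\,M$ is the required pushout.

It follows that $\mathcal R$ is closed under colimits indexed by simplicial sets with at most $\kappa$ simplices [HTT, §4.4.2]. By hypothesis it contains the corepresentable functors. Their colimit over $\mathcal C^{op}$ is the terminal functor, whose total category is $\mathcal C$. This proves the claim.

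It remains to realize each $\mathcal C$ of size $\le\kappa$ that has an initial object, say over $p$. By conservativity, $\mathcal C\simeq(\mathcal C_{>p})^\triangleleft$. The coslices of $\mathcal C_{>p}$ have initial objects over elements $q>p$, so they are realizable by induction. By the claim, $\mathcal C_{>p}\simeq\mathrm{Exit}\,N$ for a stratified $H$-manifold $N$. Then $H\times CN$ is a stratified $H$-manifold, and it realizes $\mathcal C$ by Lemma 5.1(b). ∎

**Proof of Theorem D.** For reduced $X$ and $Y$, every functor $\mathrm{Exit}\,X\to\mathrm{Exit}\,Y$ covers a unique map of posets $\psi$. Taking the disjoint union over $\psi$ in Theorem 5.2 gives full faithfulness.

The stated condition on the image is necessary, by the chain condition. Conversely, suppose $\mathcal C$ satisfies it. Then every endomorphism of $\mathcal C$ is invertible. So its isomorphism classes form a poset $P$, the functor $\mathcal C\to P$ is conservative, and $P$ satisfies the chain condition. Apply Theorem B with $\kappa$ large enough. ∎

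## 8. Proof of Theorem C

Let $X$ be a metrizable stratified space. Let $E_p$ be the space of paths $\gamma$ such that $\gamma(0)\in X_p$ and $\gamma(0,1]$ lies in one stratum of $X_{>p}$. Stratify $E_p$ by $\gamma(1)$. We call $X$ *homotopically stratified* if the following hold for every $p$.

* **(Q1)** There are an open neighbourhood $N$ of $X_p$ in $X_{\ge p}$ and a continuous $d:N\times I\to X$ with $d(u,1)=u$. The path $d(u,\cdot)$ is constant for $u\in X_p$, and lies in $E_p$ otherwise.
* **(Q2)** Given a map from a metrizable space to $E_p$, every homotopy of its initial points in $X_p$ lifts to a stratum-preserving homotopy in $E_p$.

Quinn [Q] imposes these conditions on two strata at a time. In the usual setting of finitely many strata with the frontier condition, the two formulations are equivalent by Hughes [Hu, §6].

Theorem C is part of the following statement.

**Theorem 8.1.** For $X$ complete of weight $\le\kappa$, the following are equivalent.

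1. $X\times H$ is a stratified $H$-manifold.
2. $X$ is homotopically stratified with ANR strata.
3. $X$ is Borsuk, and each $x\in X_p$ has an open neighbourhood $U\subset X_{\ge p}$ with a continuous $\sigma:U\times I\to X$ such that $\sigma(u,1)=u$, $\sigma(u,0)=\sigma(x,t)=x$, and $\sigma(u,t)$ lies in the stratum of $u$ for $t>0$.

For $Z$ over $P_{\ge p}$, write $Z\times_pI$ for $Z\times I$ with $Z\times0$ moved into stratum $p$. Maps $Z\times_pI\to X$ correspond to maps from $Z$ to the path space $\widehat E_p=E_p\cup(X_p)^I$.

**Proof of (1)⇒(2).** Condition (2) passes to retracts, so we may assume that $X$ is a conical ANR. Then (Q2) is the Borsuk property for the pair $(Z\times_pI,\ Z\times0)$.

For a chart $U=S\times CL$ of type $p$, let $\widehat E_p(U)\subset\widehat E_p$ be the open set of paths in $U$. The map $\mathrm{ev}_1:\widehat E_p(U)\to U$ is soft. To see this, we must extend a map $A\times_pI\cup Z\times1\to S\times CL$ over $Z\times_pI$. The $S$-component extends because $S$ is an ANR. The height extends as explained after (C). The $L$-component extends over $Z_{>p}\times(0,1]$ by applying the Borsuk property of $L$ successively on the intervals $[\frac1{n+1},\frac1n]$.

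By Lemma 2.1(a), $\mathrm{ev}_1:\bigcup_U\widehat E_p(U)\to X_{\ge p}$ is locally soft. Its section by constant paths over the closed set $X_p$ therefore extends to a neighbourhood. This is (Q1).

**Proof of (2)⇒(3).** Fix $x\in X_p$. We construct $\sigma$ and a Borsuk open neighbourhood of $x$. By induction and locality, $X_{>p}$ is Borsuk.

Since $X_p$ is an ANR, $x$ has an open neighbourhood $S\subset X_p$ with a continuous family of paths $\mu(a,b,\cdot)$ in $X_p$ from $a$ to $b$, for $a,b\in S$, constant when $a=b$. Put
$$r=d(\cdot,0),\qquad U=r^{-1}S,\qquad\delta=\mathrm{dist}(\cdot,X_p),\qquad T=S\times C(U_{>p}).$$
The space $T$ is Borsuk by Lemma 2.2.

By (Q2) there are paths $\Gamma_v(z,u)\in E_p$, continuous in $(v,z,u)\in I\times S\times U_{>p}$, with $\Gamma_0(z,u)=d(u,\cdot)$. The path $\Gamma_v(z,u)$ starts at $\mu(ru,z,v)$ and exits into the stratum of $u$. By a partition of unity, choose a continuous $\theta(z,u,t)\in(0,1]$, for $t>0$, such that each $\Gamma_v(z,u)[0,\theta]$ has diameter $<t$.

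Define maps $i:U\to T$ and $j:T\to X$ by
$$i(u)=(ru,[\delta(u),u]),\qquad j(z,[t,u])=\Gamma_1(z,u)(\theta(z,u,t)),\qquad j(z,*)=z,$$
where height zero denotes the vertex.

The composite $ji$ is homotopic to the inclusion $U\subset X$, by a homotopy stationary on $U_p$. Indeed, write $\theta_u=\theta(ru,u,\delta(u))$. First move through $\Gamma_v(ru,u)(\theta_u)$, with $v$ going from $1$ to $0$. These points stay within $\delta(u)$ of $ru$, which gives continuity along $U_p$. Then move through $d(u,t)$, with $t$ going from $\theta_u$ to $1$.

For $u$ near $x$, the paths $t\mapsto j(\mu(x,ru,t),[t\delta(u),u])$ run from $x$ to $ji(u)$. Following them by the homotopy above gives $\sigma$ on a smaller neighbourhood of $x$.

We now show that $U$ is Borsuk. Let $K=Z\times0\cup A\times I\subset Z'=Z\times I$, and let $h:K\to U$ be a map. Since $T$ is Borsuk, $jih$ extends to a map $k:Z'\to X$. There is a homotopy from $k|_K$ to $h$ that is stationary on $K_p$. Since $X_{>p}$ is Borsuk, its restriction to $K_{>p}$ extends to a homotopy $G:Z'_{>p}\times I\to X$ starting at $k$.

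Choose a continuous $\varepsilon:Z'\to[0,\infty)$ that vanishes on $Z'_p$ and exceeds $\mathrm{diam}\,G(z\times I)$ for $z\in K_{>p}$. This is possible by Tietze's theorem, because the track diameter is continuous on $K$ and zero on $K_p$. Choose $c:Z'_{>p}\to I$ equal to $1$ on $K_{>p}$ and to $0$ wherever $\mathrm{diam}\,G(z\times I)\ge\varepsilon(z)$.

The point $G(z,c(z))$ is within $\varepsilon(z)$ of $k(z)$. So $z\mapsto G(z,c(z))$, together with $k$ on $Z'_p$, is a continuous extension $Z'\to X$ of $h$. It sends $O\times I$ into $U$ for some neighbourhood $O$ of $A$. Thus $U^I\to U$ is locally soft, and $U$ is Borsuk.

**Proof of (3)⇒(1).** Fix $x\in X_p$, $U$ and $\sigma$ as in (3). Let $W\subset\widehat E_p$ be the space of paths in $U$ that start at $x$.

The space $W$ has weight $\le\kappa$. It is complete: by Lemma 2.2(c), each of the conditions "$\gamma[\frac1n,1]$ lies in one stratum" defines a $G_\delta$ set of paths. It is Borsuk, by the Borsuk property of $U$ for the pairs $(Z\times_pI,\ A\times_pI\cup Z\times0)$.

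*The map $\mathrm{ev}_1:W\to U$ is locally soft.* For $\gamma\in W$, the map $(v,t)\mapsto\sigma(\gamma(v),t)$ on $I^2$ equals $x$ on the two edges $vt=0$. Restrict it to the straight segment from a point of these edges to $(1,1)$. Move that point along the edges from $(1,0)$ to $(0,1)$. This gives a stratum-preserving homotopy with fixed endpoints from $\sigma(\gamma(1),\cdot)$ to $\gamma$, continuous in $\gamma$.

Now let $b:Z\to U$ be a map and $a:A\to W$ a lift of $b|_A$. Start with the map $(z,t)\mapsto\sigma(b(z),t)$ on $Z\times_pI$. Over $A$ we have just deformed it to $a$. Since $X$ is Borsuk, this deformation extends over $Z\times_pI$, keeping $Z\times\{0,1\}$ fixed. We obtain paths from $x$ to $b(z)$ that extend $a$. For $z$ near $A$ they lie in $U$, as required.

*The space $W$ is homotopy equivalent to $CL$, where $L=W_{>p}$.* Choose a continuous $\theta:(0,\infty)\times L\to(0,1]$ with $\theta(t,\gamma)\le t$ and $\mathrm{diam}\,\gamma[0,\theta(t,\gamma)]<t$. Write $\gamma^c$ for the path $v\mapsto\gamma(cv)$. Define
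$$i:W\to CL,\quad i(\gamma)=[\mathrm{dist}(\gamma,W_p),\gamma],\qquad j:CL\to W,\quad j[t,\gamma]=\gamma^{\theta(t,\gamma)},$$
where $j$ sends the vertex to the constant path.

Then $ji(\gamma)=\gamma^{c(\gamma)}$ for a continuous $c:W\to I$ that is positive on $L$. Deforming $c$ linearly to $1$ gives $ji\simeq\mathrm{id}$. Likewise the $L$-component of $ij$ is homotopic to that of the identity. So $ij\simeq\mathrm{id}$ by Lemma 5.1(a).

Both $W$ and $CL$ are complete and Borsuk. By Corollary 3.2, there is an open embedding
$$CL\times H\cong W\times H\hookrightarrow X\times H,$$
where the second map is over $X$. Its image meets $\{x\}\times H$, because $W$ contains the constant path. After a translation of $H$, the image contains any prescribed point of $\{x\}\times H$.

Thus every point of $X_p\times H$ lies in a chart $H\times CL$ of type $p$. Since $X\times H$ is complete of weight $\le\kappa$, it is a stratified $H$-manifold. ∎
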